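\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\vup}{\bar{\rm v}_\epsilon}
\newcommand{\vlo}{\underline{\rm v}_\epsilon}
\newcommand{\zlo}{\underline z}
\newcommand{\zup}{\bar z}

\begin{document}

\title{The Speed of Noisy KPP Fronts\\ beyond the Brunet--Derrida Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-dimensional KPP equations with weak multiplicative white noise, such as
\[
\partial_t u=\partial_x^2u+u(1-u)+\epsilon\sqrt{u(1-u)}\,\dot W
\quad\text{and}\quad
\partial_t u=\partial_x^2u+u(1-u)+\epsilon\sqrt{u}\,\dot W .
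\]
With $\Lambda=|\log\epsilon^2|$, we show that the front moves at speed
\[
2-\frac{\pi^2}{\Lambda^2}+\frac{6\pi^2\log\Lambda}{\Lambda^3}+\frac{2\pi^2\kappa}{\Lambda^3}+O(\Lambda^{-3-1/25}).
\]
The third term was conjectured by Brunet, Derrida, Mueller and Munier. The constant $\kappa$ is given explicitly in terms of the tail of the deterministic critical wave. No uniqueness assumption is needed.
\end{abstract}

\section{Noisy KPP fronts and the Brunet--Derrida--Mueller--Munier conjecture}

This paper concerns the speed of the front in
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+f(u)+\epsilon\sigma(u)\dot W,\qquad t\ge0,\ x\in\mathbf R,\ u\ge 0,
\end{equation}
where $\dot W$ is space-time white noise and $\epsilon$ is small. The functions $f$ and $\sigma\ge0$ are continuous, and for some $K\ge2$ and $a^*\in(0,1]$,
\begin{equation}\label{hyp}
u-Ku^2\le f(u)\le\min\{u,\,K-u^2/K\},\qquad a^*u-Ku^2\le\sigma^2(u)\le u .
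\end{equation}
If the solution stays in $[0,1]$, these conditions are needed only there. The initial function $u_0$ is nonrandom, bounded and continuous, with
\begin{equation}\label{init}
\liminf_{x\to-\infty}u_0(x)>0,\qquad u_0(x)=0\ \text{ for all large }x .
\end{equation}
The two main examples are
\begin{equation}\label{ex}
f(u)=u(1-u),\qquad\text{with}\quad\sigma^2(u)=u(1-u)_+\quad\text{or}\quad\sigma^2(u)=u .
\end{equation}
They arise from long range voter and contact processes \cite{MT}.

By a solution we mean any continuous non-negative mild solution \cite{Wal,Shi} for which $e^{-|x|}u(t,x)$ is almost surely bounded on bounded time intervals. It is adapted to a filtration $(\F_t)$ which satisfies the usual conditions and for which $W$ is a white noise. Put
\[
r(t)=\sup\{x:u(t,x)>0\},\qquad \vlo=\liminf_{t\to\infty}\frac{r(t)}t,\qquad\vup=\limsup_{t\to\infty}\frac{r(t)}t .
\]
For Wright--Fisher noise and initial data with a compact interface, the two limits agree and are nonrandom \cite{MS,MMR}.

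We first recall the deterministic wave. Call $f\in C^1[0,\infty)$ \emph{admissible} if $f(0)=0$, $f$ has a positive zero, and $1-Cu\le f'(u)\le1$ for some $C$. For such $f$ the equation $\Phi''+2\Phi'+f(\Phi)=0$ has a decreasing solution joining the first positive zero of $f$ to $0$, unique up to translation \cite{KPP,Uch}. The function $e^x\Phi(x)$ is increasing and convex, and its second derivative is $O(e^{-x/2})$. So exactly one translate satisfies
\begin{equation}\label{tail}
\Phi(x)=e^{-x}\big(x+B(f)+O(e^{-x/2})\big),\qquad x\to\infty ,
\end{equation}
and this defines $B(f)$. For $f(u)=u(1-u)$ we write $\Phi_0$ and $B_0$.

Let $\Lambda=|\log\epsilon^2|$. Brunet and Derrida \cite{BD97,BD01} predicted that noise lowers the speed from $2$ to about $2-\pi^2\Lambda^{-2}$. After a lower bound by Conlon and Doering \cite{CD}, this was proved by Mueller, Mytnik and Quastel \cite{MMQ}. For the examples (\ref{ex}) their theorem gives
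\begin{equation}\label{mmq}
2-\frac{\pi^2}{\Lambda^2}-\frac{C\log\Lambda}{\Lambda^3}\le\vlo\le\vup\le2-\frac{\pi^2}{\Lambda^2}+\frac{8\pi^2\log\Lambda}{\Lambda^3}.
\end{equation}
This leaves even the sign of the next term open. Brunet, Derrida, Mueller and Munier \cite{BDMM} argued that rare excursions far ahead of the front make that term equal to $+6\pi^2\Lambda^{-3}\log\Lambda$.

As far as we know, (\ref{mmq}) has remained the best estimate for (\ref{spde}). More is known for related particle systems. B\'erard and Gou\'er\'e \cite{BG} obtained the first correction for branching random walks with selection. Berestycki, Berestycki and Schweinsberg \cite{BBS13} established the role of the length $\log N+3\log\log N$ for branching Brownian motion with absorption. The closest result is due to Maillard \cite{Mai}. He showed that $N$-particle branching Brownian motion, suitably started and recentred at the conjectured speed, converges on the time scale $\log^3N$ to an explicit L\'evy process. As he points out, that does not determine the speed as $t\to\infty$. For fully pushed fronts, which respond much more weakly to noise, see \cite{EFHP}.

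Our main theorem proves the conjecture of \cite{BDMM} on the speed and identifies the following term. Let $\gamma$ be Euler's constant.

\begin{theorem}\label{main}
Assume (\ref{hyp}) and (\ref{init}). There are $\epsilon_0>0$ and $C<\infty$ such that for $0<\epsilon\le\epsilon_0$, for every solution of (\ref{spde}), and for both ${\rm v}=\vlo$ and ${\rm v}=\vup$, almost surely
\begin{equation}\label{resA}
\Big|{\rm v}-2+\frac{\pi^2}{\Lambda^2}-\frac{6\pi^2\log\Lambda}{\Lambda^3}\Big|\le\frac C{\Lambda^3}.
\end{equation}
If moreover $a^*=1$ and $f$ is admissible, then almost surely
\begin{equation}\label{resB}
\Big|{\rm v}-2+\frac{\pi^2}{(\Lambda+3\log\Lambda+\kappa)^2}\Big|\le\frac C{\Lambda^{3+1/25}},
\qquad\kappa=B_0+B(f)+\gamma-2\log\pi .
\end{equation}
In particular (\ref{resB}) holds for both examples (\ref{ex}), with $\kappa=2B_0+\gamma-2\log\pi$.
\end{theorem}

{\it Remark on the hypotheses.} Every noise coefficient allowed in \cite{MMQ} satisfies (\ref{hyp}), and the weak uniqueness assumed there is not used here. On the other hand, \cite{MMQ} allows $f$ to be rougher at $0$ and only linearly damped at infinity, and its upper bound allows $u_0$ to have an integrable tail. We do not treat those cases. We have not tried to optimise $\epsilon_0$ or the exponent $1/25$.

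{\it Remark on the method.} We integrate $u$ against the survival probability $\psi$ of a branching Brownian motion with absorption, which was studied in \cite{BBS11}. Hallatschek \cite{Hal} used survival probabilities as weights to close the moment equations of constrained branching walks. The linear approximation of $\psi$ is the weight used in \cite{BBS13,Mai}. The main new step is to apply $\psi$ in two frames, one slightly too fast and one slightly too slow. In each frame a smoothed front position has a drift of one sign, up to a negligible error. It then suffices to compute that drift at typical times, and the rare excursions never have to be described.

Section \ref{outline} derives the theorem from five lemmas, which are proved in Sections \ref{secsupp}--\ref{secseed}. The constant $\kappa$ comes from Section \ref{secocc}. Throughout, $\epsilon$ is small and $C$ denotes constants independent of $\epsilon$.

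\section{Outline of the proof}\label{outline}

\subsection{The test function}

For large $\ell$ put
\[
\omega=\pi/\ell,\qquad c=2\sqrt{1-\omega^2},\qquad\phi(x)=\omega^{-1}\sin(\omega x)\,\one(0\le x\le\ell).
\]
The next result is of the same kind as the estimates in \cite{DPK,BBS11}. We prove it because we need the constant.

\begin{prop}\label{ode}
The problem $\psi''-c\psi'+\psi=\psi^2$, $\psi(0)=0$, $\psi(\infty)=1$ has an increasing solution on $[0,\infty)$ which satisfies, uniformly in large $\ell$,
\begin{gather}
\psi'(0)=e^{B_0-\ell}(1+O(\ell^{-1})),\label{psia}\\
0\le\psi(x)-\psi'(0)e^{cx/2}\phi(x)\le C\psi^2(x),\label{psib}\\
\psi'(x)\le\psi(x)+\psi'(0)e^{cx/2}\one(x\le\ell/2)+C\psi^2(x),\label{psic}\\
\psi(\ell-1)\ge C^{-1},\qquad\psi'(x)\le Ce^{-(x-\ell)_+/3}.\label{psid}
\end{gather}
\end{prop}

\begin{proof}
Let $\Psi$ be the solution of $\Psi''+c\Psi'+\Psi=\Psi^2$ which leaves the saddle point $(1,0)$ downwards, translated so that $\Psi(0)=\Phi_0(0)$. We use three standard phase plane facts. Since $c<2$, $\Psi$ decreases until it reaches a first zero $x_c<\infty$. At each height it is steeper than $\Phi_0$. The unstable manifold depends smoothly on $c$, so $\Psi'(0)=\Phi_0'(0)+O(\omega^2)$ and $|\Psi'(x)|\le Ce^{x/3}$ for $x\le0$.

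Let $V=e^{cx/2}\Psi$ and $V_0=e^x\Phi_0$. On $[0,x_c]$ we have $0\le V\le V_0\le C(1+x)$ and
\[
V''+\omega^2V=F:=e^{-cx/2}V^2,\qquad V_0''=e^{-x}V_0^2 .
\]
Hence $|(V-V_0)''|\le C\omega^2(1+x)+Ce^{-x/2}|V-V_0|$, and Gronwall's inequality gives $|V-V_0|\le C\omega^2(1+x)^3$. In particular $x_c\ge\ell/C$. By variation of constants,
\[
V(x)=\alpha_1\frac{\sin\omega x}\omega+\alpha_2\cos\omega x+\int_x^{x_c}\frac{\sin\omega(z-x)}\omega F(z)\,dz,
\]
where $\alpha_1=V'(0)+\int_0^{x_c}\cos(\omega z)F\,dz$ and $\alpha_2=V(0)-\int_0^{x_c}\omega^{-1}\sin(\omega z)F\,dz$. By (\ref{tail}), the same expressions for $V_0$, with $\omega=0$ and $x_c=\infty$, equal $1$ and $B_0$. So $\alpha_1=1+O(\omega^2)$ and $\alpha_2=B_0+O(\omega^2)$.

The last integral in the display is $O(e^{-x/2})$, so positivity of $V$ forces $x_c<3\ell/2$. Now $V(x_c)=0$ reads $\tan\omega x_c=-\omega\alpha_2/\alpha_1$. Thus $x_c=\ell-B_0+O(\omega^2)$ and $V'(x_c)=-1+O(\omega^2)$. Setting $\psi(x)=\Psi(x_c-x)$ gives (\ref{psia}) and the bound on $\psi'$ in (\ref{psid}).

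For $0\le x\le\ell$,
\begin{equation}\label{duh}
\psi(x)=\psi'(0)e^{cx/2}\phi(x)+\int_0^xe^{c(x-z)/2}\phi(x-z)\psi^2(z)\,dz .
\end{equation}
This gives the lower bounds in (\ref{psib}) and (\ref{psid}). Since $\Psi$ is steeper than $\Phi_0$, we have $\psi'\ge\frac34\psi$ on $[0,\ell-C]$. So $\psi(z)\le Ce^{-3(x-z)/4}\psi(x)$ for $z\le x\le\ell$. Inserting this in (\ref{duh}) and in its derivative proves (\ref{psib}) and (\ref{psic}) on $[0,\ell]$. For $x>\ell$ they follow from (\ref{psid}).
\end{proof}

We extend $\psi$ by zero to $x<0$.

\subsection{Two moving frames}

Choose admissible functions $f_-\le f\le f_+$. For (\ref{resB}) take $f_\pm=f$. For (\ref{resA}) take $f_-(u)=u-Ku^2$ and $f_+(u)=u-(u-K)_+^2/K$. We treat two cases in parallel: case $+$ gives the upper bound and case $-$ the lower bound. Let
\[
N=\frac2{a^*\epsilon^2}\ \text{ in case }+,\qquad N=\frac2{\epsilon^2}\ \text{ in case }-,
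\]
and set
\begin{gather*}
L=\log N,\qquad\ell=L\pm300\log L,\qquad\delta=N\psi'(0)\asymp L^{\mp300},\qquad B=B(f_\pm),\\
\Delta=\frac{2\pi^2}{\ell^3}\Big|\log\frac{\delta\ell^3}{2\pi^2}+\gamma+B\Big|\asymp\frac{\log L}{L^3},\qquad\beta=\frac1{20}.
\end{gather*}
We will prove that almost surely
\begin{equation}\label{goal}
\vup\le c-\Delta(1-CL^{-\beta})\ \text{ in case }+,\qquad\vlo\ge c+\Delta(1-CL^{-\beta})\ \text{ in case }-.
\end{equation}
Since $c=2-\pi^2\ell^{-2}+O(L^{-4})$, (\ref{psia}) and Taylor's formula give
\[
c\mp\Delta=2-\frac{\pi^2}{\big(L+3\log L+B_0+B+\gamma-\log(2\pi^2)\big)^2}+O\Big(\frac{\log^2L}{L^4}\Big).
\]
We always have $L=\Lambda+O(1)$, and $L=\Lambda+\log2$ when $a^*=1$. So (\ref{goal}) implies Theorem \ref{main}.

Time will be divided into blocks. The scales are
\[
D=L^3,\quad T=L^7,\quad x_*=L^8,\quad\eta=L^{-25},\quad\rho=(\eta/2L)^5,\quad\zlo=L^{-\beta},\quad\zup=\beta\log L .
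\]
A block is specified by a finite stopping time $t_*$ and an $\F_{t_*}$-measurable point $z_*$. In case $+$ we always take $z_*=r(t_*)+6L$. Put
\[
v(t,x)=u(t_*+L+t,\;z_*+x+ct),\qquad\GG_t=\F_{t_*+L+t},\qquad g(v)=v-f(v).
\]
Then $0\le g(v)\le Kv^2$. Writing $W$ also for the shifted noise, we have
\begin{equation}\label{veq}
\partial_tv=\partial_x^2v+c\,\partial_xv+v-g(v)+\epsilon\sigma(v)\dot W .
\end{equation}
Let $\xi$ solve $\partial_t\xi=\partial_x^2\xi+c\,\partial_x\xi+\epsilon\sigma(v)\dot W$ with $\xi(0,\cdot)=0$. Consider the conditions
\begin{equation}\label{reg}
v(t,x)\le L,\quad|\xi(t,x)|\le N^{-1/3},\quad|v(t,x)-v(t,x')|\le L|x-x'|^{1/5}\qquad(|x|,|x'|\le x_*)
\end{equation}
and, in case $+$ only,
\begin{equation}\label{reg2}
v(t,x)=0\qquad(x\ge x_*/2).
\end{equation}
Let $\tau_0$ be the minimum of $T$ and the infimum of the times at which one of these conditions fails.

\begin{lemma}\label{lemreg}
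$\PP(\tau_0<T\mid\F_{t_*})\le L^{-20}$.
\end{lemma}

Let $\zeta(x)=(1-e^{c(x-x_*)})_+$. This cutoff is $1-O(e^{-x_*/2})$ for $x\le x_*/2$. For $|y|\le3D$ define
\begin{align*}
Z_t(y)&=N\!\int v(t,x)\psi(x-y)\zeta(x)\,dx,&G_t(y)&=N\!\int g(v(t,x))\psi(x-y)\zeta(x)\,dx,\\
Q_t(y)&=N\!\int v(t,x)\psi^2(x-y)\zeta(x)\,dx,&A_t(y)&=\delta\zeta(y)v(t,y)+cN\psi(x_*-y)v(t,x_*).
\end{align*}
The function $Z_t$ is $C^1$ and non-increasing in $y$. By (\ref{psid}),
\begin{equation}\label{ZQ}
Z_t(y+2L)\le N\int_{y+2L}^\infty v(t,x)\zeta(x)\,dx\le CQ_t(y)\le CZ_t(y).
\end{equation}

\begin{lemma}\label{lemdrift}
Fix $|y|\le3D$. For $t<\tau_0$,
\begin{equation}\label{dZ}
dZ=\big(A-G+Q+O(N^{-1})\big)dt+dM,\qquad d\langle M\rangle=2\tilde Q\,dt,
\end{equation}
where $M$ is a martingale, $\tilde Q\le Q/a^*$ in case $+$, and $\tilde Q\le Q$ in case $-$. The drift of $1-e^{-Z}$ is
\begin{equation}\label{drift}
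\le-e^{-Z}G+L^{-20}\ \text{ in case }+,\qquad\ge e^{-Z}A-L^{-20}\ \text{ in case }-.
\end{equation}
In both cases, for $s\ge0$, on $\{s<\tau_0\}$,
\begin{equation}\label{budget}
\EE\Big[\int_s^{\tau_0}e^{-2Z}(A+G+Q)\,dt\Bigm|\GG_s\Big]\le C .
\end{equation}
\end{lemma}

The central estimate bounds the time that the front can spend in an interval of the moving frame.

\begin{lemma}\label{lemocc}
Let $I=[y',y'']\subset[-2D,2D]$ have length $|I|\ge1$. In both cases, for $s\ge0$, on $\{s<\tau_0\}$,
\[
\EE\Big[\int_s^{\tau_0}\one\big(Z_t(y')\ge\zup,\ Z_t(y'')\le\zlo\big)\,dt\Bigm|\GG_s\Big]\le(1+CL^{-\beta})\frac{|I|}\Delta .
\]
\end{lemma}

Here is the idea behind it. The integral $\int_I(1-e^{-Z_t(y)})dy$ is a smoothed position of the front. At typical times $v$ is close to a translate of the critical wave. Then $-\partial_yZ\approx Z$, and the term $G$ or $A$ in (\ref{drift}) is about $Z\lambda(Z)$, where
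\begin{equation}\label{lambda}
\lambda(z)=\frac{2\pi^2}{\ell^3}\Big|\log\frac{\delta\ell^3}{2\pi^2z}+B\Big| .
\end{equation}
So at those times the position moves at rate about $\int_0^\infty e^{-z}\lambda(z)dz\approx\Delta$. By (\ref{drift}), the remaining times cannot undo this motion.

\subsection{Upper bound}

We need to pass from the mass of $u$ to its support.

\begin{lemma}\label{lemsupp}
Let $t_*$ be a finite stopping time and let $R$ be $\F_{t_*}$-measurable.

(i) If $r(t_*)\le R$, then for $x\ge0$,
\[
\PP\big(r(t_*+t)>R+4t+2L+x\text{ for some }t\ge2\mid\F_{t_*}\big)\le CN^{-1}e^{-x/2}.
\]

(ii) If $r(t_*)\le R+L^9$ and $N\int_R^\infty u(t_*,x)dx\le p\le1$, then
\[
\PP\big(r(t_*+3)>R+3L\mid\F_{t_*}\big)\le Cp+N^{-1/3}.
\]
\end{lemma}

\begin{proof}[Proof of the upper bound in (\ref{goal})]
We are in case $+$. By Lemma \ref{lemsupp}(i) and Lemma \ref{lemseed}(i) below, $r(t)$ is finite for $t\ge L$. Let $t_0=L$. Given $t_n$, consider the block with $t_*=t_n$, and put
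\[
\tau=\tau_0\wedge\inf\{t:Z_t(0)\ge L^{-6}\text{ or }Z_t(-D)\le L^{-1}\},\qquad t_{n+1}=t_n+L+\tau+3 .
\]
Apply Lemma \ref{lemocc} with $I=[-D-2L,0]$. It counts every $t<\tau$ except those with $Z_t(-D-2L)<\zup$. At such times (\ref{ZQ}) gives $e^{-2Z}Q\ge C^{-1}L^{-1-2\beta}$ at $y=-D-2L$. By (\ref{budget}) their expected total length is at most $CL^{1+2\beta}$. Hence
\begin{equation}\label{exit}
\EE[\tau-s\mid\GG_s]\le(1+CL^{-\beta})D/\Delta\le L^6\qquad\text{on }\{s<\tau\}.
\end{equation}
Markov's inequality on successive intervals of length $2L^6$ now shows that $\tau=T$ has probability at most $L^{-20}$. Here and below, probabilities are conditional on $\F_{t_n}$.

By Lemma \ref{lemsupp}(i), $Z_0(0)=0$ with probability at least $1-C/N$. On that event, (\ref{drift}) shows that $Z(0)$ reaches $L^{-6}$ by time $\tau_0$ with probability at most $CL^6TL^{-20}$. Using also Lemma \ref{lemreg}, we find that with probability at least $1-CL^{-7}$,
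\[
\tau<\tau_0,\qquad Z_\tau(0)\le L^{-6},\qquad Z_\tau(-D)\le L^{-1}.
\]
On this event apply (\ref{ZQ}) and Lemma \ref{lemsupp}(ii) at time $t_n+L+\tau$, taking for $R$ the points with frame coordinates $-D+2L$ and $2L$. For $X_n=r(t_{n+1})-r(t_n)-c(t_{n+1}-t_n)$ we get
\[
\PP(X_n>11L-D)\le CL^{-1},\qquad\PP(X_n>11L)\le CL^{-6}.
\]
Lemma \ref{lemsupp}(i) also gives $\PP(X_n>5T+x)\le Ce^{-x/2}$. So $\max\{X_n,-D\}$ has conditional mean at most $-D+CL^2$, and its second moment is bounded uniformly in $n$. The strong law for martingale differences yields
\[
r(t_n)-ct_n\le-nD(1-C/L)+o(n),\qquad nL\le t_n\le n(1+CL^{-\beta})D/\Delta+o(n).
\]
Finally, Lemma \ref{lemsupp}(i) and Borel--Cantelli give $r(t)\le r(t_n)+o(n)$ uniformly for $t\in[t_{n+1},t_{n+2}]$. The upper bound follows.
\end{proof}

\subsection{Lower bound}

Call $(t,x)$ a \emph{seed} if $u(t,\cdot)\ge\eta/2$ on $[x,x+\rho]$. As in \cite{CD,MMQ} we use oriented percolation, but only to limit the loss when a block fails.

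\begin{lemma}\label{lemseed}
(i) Almost surely there is a seed at every time $t\ge L$.

(ii) Let $t_*$ be a finite stopping time and $(t_*,z)$ a seed, with $z$ measurable for $\F_{t_*}$. There are events $E_j\in\F_{t_*+(j+2)L}$, $j\ge0$, with $\PP(E_j\mid\F_{t_*})\le N^{-j-1}$ and the following properties. Outside $E_0$, $u(t_*+L,\cdot)\ge1/(8K)$ on $[z-3,z+3]$. Outside $\bigcup_jE_j$, for every $t\ge L$ there is a seed $(t_*+t,x)$ with $x\ge z-t$.
\end{lemma}

\begin{proof}[Proof of the lower bound in (\ref{goal})]
We are in case $-$. Let $t_0=L$. Given $t_n$, let $(t_n,b_n)$ be the rightmost seed at that time. Consider the block with $t_*=t_n$ and $z_*=b_n$, and put
\[
\tau=\tau_0\wedge\inf\Big\{t:Z_t(0)\le\zup\text{ or }\max_{D\le x\le x_*}v(t,x)\ge\eta\Big\},\qquad t_{n+1}=t_n+L+\tau .
\]

We first check that (\ref{exit}) holds again. Let $k=\lceil L\rceil$ and $y_j=D+2Lj$ for $0\le j\le k$. Lemma \ref{lemocc} with $I=[0,y_k]$ counts every $t<\tau$ except those with $Z_t(y_k)>\zlo$. Before $\tau$ we have $Z(y_j)\le N^2$ and $G(y_j)\le K\eta Z(y_j)$. By (\ref{dZ}) and (\ref{ZQ}), the drift of $\log(2+Z(y_j))$ is therefore at least
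\[
\frac{Q(y_j)}{2(2+Z(y_j))}-L^{-20}\ge\frac{Z(y_{j+1})}{C(2+Z(y_j))}-L^{-20},\qquad j<k.
\]
If $Z(y_k)>\zlo$, then $Z(y_k)/Z(y_0)\ge e^{-3k}$, so $Z(y_{j+1})\ge e^{-3}Z(y_j)$ for some $j$. For that $j$ the last fraction is at least $\zlo/C$. Since $0\le\sum_{j<k}\log(2+Z(y_j))\le CL^2$, the uncounted times have expected length at most $CL^{2+\beta}$. This proves (\ref{exit}), and again $\tau=T$ has probability at most $L^{-20}$.

By Lemma \ref{lemseed}(ii) and (\ref{psib}), $Z_0(0)\ge\delta/C\ge L$ with probability at least $1-1/N$. On that event, (\ref{drift}) shows that $Z(0)$ falls to $\zup$ by time $\tau_0$ with probability at most $e^{\zup}(e^{-L}+TL^{-20})\le L^{-12}$. Say that the block \emph{succeeds} if $\tau<\tau_0$ and $Z_\tau(0)>\zup$. We have shown that it fails with conditional probability at most $L^{-11}$. If it succeeds, then $v(\tau,x)\ge\eta$ for some $x\in[D,x_*]$. By (\ref{reg}), $v(\tau,\cdot)\ge\eta/2$ on $[x-\rho,x]$, so
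\begin{equation}\label{gain}
b_{n+1}\ge b_n+c(t_{n+1}-t_n)+D-3L .
\end{equation}

Let $E_{n,j}$ be the events of Lemma \ref{lemseed} for the seed $(t_n,b_n)$. Call $n$ \emph{bad} if its block fails or some $E_{n,j}$ occurs, and \emph{good} otherwise. Let $\mathcal N_n$ be the number of bad indices up to $n$. Since $E_{n,j}\in\F_{t_{n+j+2}}$, the variables $Y_{n,j}=\one_{E_{n,j}}-\PP(E_{n,j}\mid\F_{t_n})$ and $Y_{n',j}$ are orthogonal when $|n-n'|\ge j+2$. Hence
\[
\Big\|\sum_{i<n}\sum_jY_{i,j}\Big\|_2\le\sum_j\big(n(2j+3)N^{-j-1}\big)^{1/2}\le C\sqrt n .
\]
Apply Chebyshev's inequality and Borel--Cantelli along the squares, and the martingale strong law to the failures. As $\mathcal N_n$ is monotone, we get $\limsup\mathcal N_n/n\le L^{-10}$ almost surely.

Between adjacent good indices we use (\ref{gain}). If $n<n'$ are successive good indices with bad ones between them, Lemma \ref{lemseed}(ii) gives
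\[
b_{n'}-ct_{n'}\ge b_n-ct_n-CT(n'-n-1).
\]
For $t\in[t_n,t_{n+1}]$ the same lemma gives $r(t)\ge b_i-(t-t_i)$, where $i$ is the last good index below $n$. Adding these inequalities,
\[
r(t)-ct\ge n(D-3L)-CT\mathcal N_n-o(n)\ge nD(1-C/L)-o(n).
\]
By (\ref{exit}), $t\le t_{n+1}\le n(1+CL^{-\beta})D/\Delta+o(n)$. The lower bound follows.
\end{proof}

\section{Moments and support}\label{secsupp}

Here we prove Lemmas \ref{lemsupp} and \ref{lemreg}. We measure time from $t_*$, and all expectations are conditional on $\F_{t_*}$. Let $H_t$ be the heat semigroup, and also its kernel.

\begin{lemma}\label{lemmom}
For every $q\ge1$ there is $C_q$, independent of $u(0,\cdot)$ and $\epsilon$, such that
\begin{equation}\label{mom}
\EE\|u\|^q_{C^{1/5}(\Gamma)}\le C_q
\end{equation}
for all rectangles $\Gamma\subset[1,\infty)\times\mathbf R$ with sides at most $3$. For every $R$ and $x\ge R+1$,
\begin{equation}\label{first}
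\EE u(t,x)\le Ce^{3t-(x-R)}+e^{2t}H_t\big(u(0,\cdot)\one_{(R,\infty)}\big)(x).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{hyp}), $f(u)\le2u-u^2/K$. Fix $x$ and let $m_t=\int u(t,z)e^{-3\sqrt{1+(z-x)^2}}dz$. By Jensen's inequality its drift is at most $Cm-m^2/C$, and its quadratic variation rate is at most $m$. It\^o's formula gives $\frac d{dt}\EE m^q\le C_q-(\EE m^q)^{1+1/q}/C_q$ for $q\ge2$. Thus $\EE m_t^q\le C_q$ for $t\ge1/4$, whatever the value of $m_0$.

Since $f(u)\le u$,
\[
u(t,x)\le e^hH_hu(t-h,\cdot)(x)+\epsilon\int_{t-h}^t\!\int e^{t-s}H_{t-s}(x-z)\sigma(u(s,z))\,W(ds,dz).
\]
The first term is at most $C_hm_{t-h}$, so $\EE u$ is bounded. As $\sigma^2(u)\le u$, Burkholder's inequality bounds the $2q$-th moment of the second term by the supremum of the $q$-th moments of $u$. Doubling $q$ repeatedly, with $h=\frac18,\frac1{16},\dots$, gives $\EE u(t,x)^q\le C_q$ for $t\ge1/2$. So $f(u)$ and $\sigma(u)$ have bounded moments of all orders. The mild equation, started half a time unit before $\Gamma$, and Kolmogorov's criterion now give (\ref{mom}) in the usual way \cite{Wal,Shi}.

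The function $w=\EE u$ is at most $e^tH_tu(0,\cdot)$. By Jensen's inequality it is a subsolution of $\partial_tw=\partial_x^2w+2w-w^2/K$. The function $k(x)=\sinh^{-2}((x-R)/2)$ satisfies $k''=k+\frac32k^2$. Therefore $2Ke^{3t}k$ plus the last term of (\ref{first}) is a supersolution on $x>R$ which is infinite at $R$. The maximum principle gives (\ref{first}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemsupp}]
We use the Laplace functional method, as in \cite{Tri}. For $s\ge1$ let $\Gamma=[s+1,s+2]\times[x,x+1]$ and $\Gamma'=[s,s+2]\times[x-1,x+2]$, and put $\theta=\EE\iint_{\Gamma'}u$. We claim that
\begin{equation}\label{box}
\PP(u\not\equiv0\text{ on }\Gamma)\le C(N\theta+\theta^{1/2}).
\end{equation}
We may assume $0<\theta\le1$. Let $a_0=a^*/(2K)$. If $\max_{\Gamma'}u>a_0$ and $\|u\|_{C^{1/5}(\Gamma')}\le\theta^{-1/20}$, then $\iint_{\Gamma'}u\ge\theta^{1/2}/C$. So Markov's inequality and (\ref{mom}) give $\PP(\max_{\Gamma'}u>a_0)\le C\theta^{1/2}$.

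Take a smooth $\chi:\Gamma'\to[0,1]$ which equals $1$ near $\Gamma$ and $0$ near the parabolic boundary of $\Gamma'$. For $k\ge1$ put
\[
d(t,z)=k^{-1}+(s+1-t)_++{\rm dist}(z,[x,x+1])^2,\qquad\Theta=\frac{60\chi}{a^*\epsilon^2d}.
\]
On $\Gamma'$ we have $(\partial_t+\partial_z^2+1)d^{-1}\le15d^{-2}$. Hence $(\partial_t+\partial_z^2+1)\Theta-\frac14a^*\epsilon^2\Theta^2$ is non-positive near $\Gamma$, and at most $CN$ elsewhere, uniformly in $k$. Until $u$ exceeds $a_0$ in $\Gamma'$ we have $\sigma^2(u)\ge a^*u/2$ there. Up to that time the process $1-\exp(-\int u\Theta\,dz)$, which starts from $0$, has drift at most $CN\int_{x-1}^{x+2}u\,dz$. Stop it also at the first $t\ge s+1$ with $\int_x^{x+1}u\,dz\ge k^{-1/2}$, when $\int u\Theta\,dz\ge k^{1/2}$. Taking expectations and letting $k\to\infty$ proves (\ref{box}).

Now take $R=0$. For (i), apply (\ref{box}) with $s=n\ge1$ and left endpoints $4n+2L+x+j$, $j\ge0$. By (\ref{first}), $\theta\le CN^{-2}e^{-n-x-j}$, and we sum over $n$ and $j$.

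For (ii), take $s=1$ and left endpoints $2L+j$. By (\ref{first}), $\theta_j\le CN^{-2}e^{-j}+\theta_j'$, where $\sum_j\theta_j'\le Cp/N$, and $\theta_j'\le CN^{-1}e^{-(j-L^9)}$ for $j\ge L^9$. Thus $\sum_jN\theta_j\le Cp+C/N$. By Cauchy--Schwarz, $\sum_j\theta_j^{1/2}\le CL^5N^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemreg}]
In the original coordinates, the region $0\le t\le T$, $|x|\le x_*$ is covered by $O(L^{15})$ unit squares $\Gamma$. On each of them (\ref{mom}) holds. Burkholder's inequality and Kolmogorov's criterion also give $\EE\sup_\Gamma|\xi|^q\le C_q(\epsilon T)^q$. Markov's inequality with $q$ large shows that (\ref{reg}) holds on $[0,T]$ with probability at least $1-L^{-21}$. In case $+$, Lemma \ref{lemsupp}(i) shows that with probability at least $1-C/N$ we have $v(t,x)=0$ whenever $x\ge3t$. This implies (\ref{reg2}).
\end{proof}

\section{Proof of Lemma \ref{lemdrift}}

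Let $\varphi=N\psi(\cdot-y)\zeta$. We have $\zeta''=c\zeta'$ on $x<x_*$. So the distribution $\varphi''-c\varphi'+\varphi$ equals $N\psi^2\zeta+2N\psi'\zeta'$, plus a point mass $\delta\zeta(y)$ at $y$ and a point mass $cN\psi(x_*-y)$ at $x_*$. Since $v$ is continuous, mollification allows us to test (\ref{veq}) against $\varphi$. By (\ref{psid}), $|\psi'(x-y)\zeta'(x)|\le Ce^{-x_*/10}$ for all $x$, so this term contributes $O(N^{-1})$. This proves (\ref{dZ}), with
\[
\tilde Q=\tfrac12\epsilon^2N^2\int\sigma^2(v)\psi^2(x-y)\zeta^2\,dx .
\]
The upper bounds on $\tilde Q$ follow from $\sigma^2(v)\le v$.

We claim that if $t<\tau_0$ and $Z_t(y)\le L$, then $v(t,x)\le\eta$ for all $x\in[y,x_*]$ in case $-$, and for all $x$ with $N\psi(x-y)\ge L^{300}$ in case $+$. Suppose that $v(t,x)>\eta$ at such a point. By (\ref{reg}), $v\ge\eta/2$ at all points of $[-x_*,x_*]$ within distance $\rho$ of $x$. Also $\varphi(x')\ge C^{-1}L^{300}|x'-x|$ on $[x,x+\rho]$ if $x\le x_*-1$, and on $[x-\rho,x]$ otherwise. Here we used (\ref{psib}), (\ref{psid}) and the monotonicity of $\psi$. Hence $Z\ge C^{-1}L^{300}\eta\rho^2\ge C^{-1}L^{15}$, a contradiction.

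In case $-$ it follows that $G\le K\eta Z$ when $Z\le L$. We always have $G\le KLZ$. Therefore
\begin{equation}\label{negm}
e^{-Z/2}G\le L^{-21}.
\end{equation}
In case $+$, (\ref{reg2}) and (\ref{hyp}) give $A\le\delta L$ and
\[
Q-\tilde Q\le CN\int v^2\psi^2(x-y)\zeta\,dx+N^{-1}.
\]
The region where $N\psi<L^{300}$ contributes at most $N^{-1/2}$. The rest contributes at most $C\eta Z$ when $Z\le L$, and at most $CLZ$ always. Therefore
\begin{equation}\label{negp}
e^{-Z}\big(A+(Q-\tilde Q)_+\big)\le L^{-21}.
\end{equation}

For $k>0$ the drift of $k^{-1}(1-e^{-kZ})$ is $e^{-kZ}(A-G+Q-k\tilde Q+O(N^{-1}))$. With $k=1$, (\ref{negm}) and (\ref{negp}) give (\ref{drift}). In case $-$ with $k=\frac12$, the drift is at least $\frac12e^{-Z/2}(A+G+Q)-L^{-20}$. In case $+$ with $k=2$, it is at most $-e^{-2Z}(A+G+Q)+L^{-20}$. These processes are bounded and $TL^{-20}\le1$, so (\ref{budget}) follows.\qed

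\section{Proof of Lemma \ref{lemocc}}\label{secocc}

Let $\mu$ be the measure $\PP(\,\cdot\mid\GG_s)\otimes dt\otimes dy$, restricted to $s\le t<\tau_0$ and $y\in I$. Put
\[
J_t(y)=A+G+Q+Nv(t,y+\ell)+\delta\int_y^{y+1}v(t,x)\,dx,\qquad\hat J=J\,\one(Z\le\zup+1).
\]
The weight $e^{-2Z_t(y)}$ is non-decreasing in $y$, and $Q_t(y)\ge C^{-1}N\int_{y+\ell-1}^{y+\ell}v\,dx$ by (\ref{psid}). By Fubini's theorem, the weighted integrals over $I$ of the last two terms of $J$ are therefore at most $C\int_{y'}^{y''+1}e^{-2Z}(Q+A)dy$. So (\ref{budget}) gives
\begin{equation}\label{J}
\int e^{-2Z}J\,d\mu\le C|I|,\qquad\int\hat J\,d\mu\le CL^{2\beta}|I| .
\end{equation}
Let $\mathcal R=\{\zlo\le Z_t(y)\le\zup\}$. Call a set \emph{small} if its $\mu$-measure is at most $CL^{11/4}|I|$. We will remove finitely many small sets from $\mathcal R$, and we write $\mathcal R'$ for what remains. The scales used are
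\[
x_0=\log^2L,\qquad x_1=L^{1/2},\qquad S_1=L^{7/4},\qquad S=L^{2+\beta}.
\]

\medskip\noindent{\it Step 1: $Z$ varies slowly.} After removing a small set, we have $t\ge s+2S$ and
\begin{equation}\label{slow}
|Z_{t'}(y)-Z_t(y)|\le L^{-3\beta}\qquad\text{for }t-2S\le t'\le t .
\end{equation}
Indeed, if (\ref{slow}) fails on $\mathcal R$, then $e^{-2Z}$ oscillates by at least $L^{-5\beta}/C$ during $[t-2S,t]$. By (\ref{dZ}), its absolute drift and its quadratic variation rate are at most $C(e^{-2Z}J+N^{-1})$. Apply the inequalities of Markov and Doob, integrate in $t$ and $y$, and use (\ref{J}). The exceptional set has measure at most $CL^{10\beta}S|I|$, so it is small.

\medskip\noindent{\it Step 2: the linear region.} For fixed $y$ let $U(t,x)=\delta e^{cx/2}v(t,y+x)$. Then
\[
\partial_tU=\partial_x^2U+\omega^2U-\delta e^{cx/2}g(v)+\epsilon\delta e^{cx/2}\sigma(v)\dot W .
\]
The Dirichlet kernel of $\partial_x^2+\omega^2$ on $[0,\ell]$ is
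\[
p_h(x,z)=\frac2\ell\sum_{n\ge1}e^{-(n^2-1)\omega^2h}\sin(n\omega x)\sin(n\omega z).
\]
From $|\sin n\theta|\le n|\sin\theta|$ we get
\begin{equation}\label{ker1}
p_h(x,z)\le C(h^{-3/2}+\ell^{-3})\phi(x)\phi(z),\qquad p_S(x,z)=\frac{2\pi^2}{\ell^3}\phi(x)\phi(z)\big(1+O(L^{-10})\big).
\end{equation}
Away from the diagonal, scaling and the method of images give, for all $h>0$,
\begin{equation}\label{ker2}
p_h(x,z)\le C\ell^{-3}\phi(x)\phi(z),\qquad x\le\ell/12,\quad z\ge\ell/3 .
\end{equation}
We also have
\begin{equation}\label{ker3}
\int_0^Sp_h(x,z)\,dh\le(1+CL^{-1/4})\phi(z),\qquad x\le x_1 .
\end{equation}
To see this, note that the Dirichlet Green function of $\partial_x^2$ is at most $z(\ell-z)/\ell\le\phi(z)$. So the range $h\le L^{3/2}$ contributes at most $e^{\omega^2L^{3/2}}\phi(z)$, and (\ref{ker1}) handles the rest. Dividing (\ref{ker3}) by $\phi(z)$ and letting $z$ tend to an endpoint gives $\int_0^S|\partial_zp_h(x,z)|dh\le C$ for $z=0,\ell$.

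By (\ref{psib}), $\int_0^\ell\phi U\,dx=Z(1+O(L^{-10}))+O(Q)$. Suppose that $s+S\le t<\tau_0$ and $Z(y)\le\zup+1$ throughout $[t-S,t]$. For $0<x\le x_1$, Duhamel's formula on $[0,\ell]$ then reads
\begin{equation}\label{rep}
U(t,x)=\frac{2\pi^2}{\ell^3}\phi(x)\big\{Z_{t-S}+O(L^{-9}+\hat J_{t-S})\big\}+\mathcal B(t,x)-\mathcal K(t,x)+\mathcal M(t,x).
\end{equation}
Here, with $\iota_{t'}=\one(Z_{t'}(y)\le\zup+1,\ t'<\tau_0)$,
\begin{align*}
\mathcal B(t,x)&=\sum_{z=0,\ell}\int_{t-S}^t\iota_{t'}|\partial_zp_{t-t'}(x,z)|\,U(t',z)\,dt'\ \ge0,\\
\mathcal K(t,x)&=\int_{t-S}^t\!\int_0^\ell\iota_{t'}\,p_{t-t'}(x,z)\,\delta e^{cz/2}g(v(t',y+z))\,dz\,dt'\ \ge0,\\
\mathcal M(t,x)&=\epsilon\int_{t-S}^t\!\int_0^\ell\iota_{t'}\,p_{t-t'}(x,z)\,\delta e^{cz/2}\sigma(v(t',y+z))\,W(dt',y+dz).
\end{align*}
We use these definitions for all $t\ge s+S$, and set the three terms to zero for smaller $t$.

Since $\delta e^{c\ell/2}\le CN$, we have $U(t',0)+U(t',\ell)\le CJ_{t'}$. So (\ref{ker3}), (\ref{psib}) and (\ref{J}) give
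\begin{equation}\label{L1}
\int(\mathcal B+\mathcal K)(t,x)\,d\mu\le CL^{2\beta}|I| .
\end{equation}
In the quadratic variation of $\mathcal M$, the range $z\le\ell/3$ contributes at most $C\epsilon^2\delta^2e^{2\ell/3}LS\le N^{-1/4}$. By (\ref{ker2}) and (\ref{psib}), the range $z\ge\ell/3$ contributes at most $Cx^2\ell^{-6}\int_{t-S}^t\iota_{t'}Q_{t'}dt'$. Thus
\begin{equation}\label{L2}
\int\mathcal M(t,x)^2\,d\mu\le C(1+x^2)L^{-4+3\beta}|I| .
\end{equation}

For a function $F$ of time let $\langle F\rangle_t=L^{-1}\int_0^{S_1}e^{-h/L}|F(t-h)|\,dh$. Backward time shifts, and hence this average, do not increase norms in $L^1(\mu)$ or $L^2(\mu)$. By (\ref{J}), (\ref{L1}) and (\ref{L2}), each of the following bounds fails on a set of measure at most $C|I|$ times the power on its right:
\[
\begin{array}{ll}
\hat J_t+\hat J_{t-S}+\langle\hat J\rangle_{t-S}\le L^{-1},&L^{1+2\beta};\\[3pt]
\langle(\mathcal B+\mathcal K)(\cdot,x_1)\rangle_t\le x_1L^{-3-3\beta},&L^{5/2+5\beta};\\[3pt]
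|\mathcal M(t,x_0)|\le x_0L^{-3-3\beta},\quad\langle\mathcal M(\cdot,x_1)\rangle_t\le x_1L^{-3-3\beta},\qquad&L^{2+9\beta};\\[3pt]
\int_0^{x_1}(\mathcal B+|\mathcal M|)(t,x)\,dx\le L^{-2},&L^{5/2+2\beta}.
\end{array}
\]
As $\beta=1/20$, all these sets are small, and we remove them. Put
\[
a=2\pi^2\ell^{-3}Z_t(y),
\]
so that $a\ge L^{-3-\beta}$ on $\mathcal R$. Note that $\phi(x)=x(1+O(L^{-1}))$ for $x\le x_1$. From (\ref{slow}) and (\ref{rep}) we obtain, on $\mathcal R'$,
\begin{gather}
\langle U(\cdot,x_1)-ax_1\rangle_t\le Cax_1L^{-2\beta},\label{atx1}\\
U(t,x_0)+\mathcal K(t,x_0)\ge ax_0(1-CL^{-2\beta}),\label{atx0}
\end{gather}
and also $\int_0^{x_1}U(t,x)dx\le L^{-1}$.

By (\ref{psic}), $-\partial_yZ\le Z+\int_0^{\ell/2}U\,dx+CQ$. By (\ref{psib}), $\int_z^{\ell/2}U\,dx\le CZ/z$ for $1\le z\le\ell/2$. Taking $z=x_1$ and $z=1$ gives
\begin{equation}\label{slope}
-\partial_yZ\le(1+CL^{-1/2})Z\ \text{ on }\mathcal R',\qquad-\partial_yZ\le C(Z+J)\ \text{ everywhere}.
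\end{equation}

\medskip\noindent{\it Step 3: comparison with the wave.} This step is pathwise. Fix a point of $\mathcal R'$. Let $\Phi$ be the wave (\ref{tail}) for $f_\pm$, and let $m=\log(a/\delta)$. Then $\pm m\asymp\log L$, and $\pm a(m-B)=Z\lambda(Z)$ by (\ref{lambda}). On $[t-S_1,t]\times[-x_0,x_1]$ define
\[
w(t',x)=\pm\delta e^{cx/2}\Big\{(v-\xi)(t',y+x)-\Phi\big(x-m+(2-c)(t-t')\big)\Big\}.
\]
The function $v-\xi$ satisfies $(\partial_{t'}-\partial_x^2-c\,\partial_x)(v-\xi)=f(v)$. The shifted wave satisfies the same equation with right side $f_\pm(\Phi)$. Since $f_-\le f\le f_+$ and $f_\pm$ is admissible,
\[
\pm\big(f(v)-f_\pm(\Phi)\big)\le\pm\big(f_\pm(v)-f_\pm(\Phi)\big)=\pm q\,(v-\Phi)
\]
for a function $q$ with $-CL\le q\le1$. By (\ref{reg}) it follows that, in the sense of distributions,
\[
\partial_{t'}w\le\partial_x^2w+(q-c^2/4)w+N^{-1/4},\qquad q-c^2/4\le\omega^2 .
\]
By the maximum principle, $w$ is at most $e^{\omega^2S_1}\le2$ times the solution of the heat equation with source $N^{-1/4}$ and data $|w|$ on the parabolic boundary. We estimate that solution at $(t,x)$ for $|x|\le x_0$.

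The source contributes at most $S_1N^{-1/4}$. The initial data are at most $e^{2x_1}$, and contribute at most $Ce^{2x_1-S_1/L}$. The data at $-x_0$ are at most $CL\delta e^{-cx_0/2}$. Each of these three bounds is below $L^{-10}$.

At $x_1$, (\ref{tail}) and $(2-c)S_1\le CL^{-1/4}$ give
\[
|w(t',x_1)|\le|U(t',x_1)-ax_1|+Cax_1L^{-1/4}.
\]
By (\ref{ker2}), applied to the interval $[-x_0,x_1]$, the Poisson kernel of this boundary at time lag $h$ is at most $Cx_0x_1^{-3}e^{-h/L}$. So this boundary contributes at most $Cx_0x_1^{-1}\langle w(\cdot,x_1)\rangle_t$. With (\ref{atx1}) we conclude that
\begin{equation}\label{wbd}
w(t,x)\le Cax_0L^{-2\beta},\qquad|x|\le x_0 .
\end{equation}

In case $-$ take $x=0$. By (\ref{tail}), $U(t,0)\ge a(B-m)-Cax_0L^{-2\beta}$, and so
\begin{equation}\label{Alow}
A_t(y)\ge(1-L^{-\beta})Z\lambda(Z)\qquad\text{on }\mathcal R'.
\end{equation}
In case $+$ take $x=x_0$. By (\ref{tail}), $U(t,x_0)\le a(x_0-m+B)+Cax_0L^{-2\beta}$. Comparing with (\ref{atx0}) gives
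\begin{equation}\label{Klow}
\mathcal K(t,x_0)\ge(1-L^{-\beta})Z\lambda(Z)\qquad\text{on }\mathcal R'.
\end{equation}

\medskip\noindent{\it Step 4: conclusion.} Since $0\le1-e^{-Z}\le1$, (\ref{drift}) bounds $\int e^{-Z}A\,d\mu$ in case $-$, and $\int e^{-Z}G\,d\mu$ in case $+$, by $(1+L^{-13})|I|$. In case $+$, (\ref{slow}), (\ref{ker3}) and (\ref{psib}) also give
\[
\int_{\mathcal R'}e^{-Z_t}\mathcal K(t,x_0)\,d\mu\le(1+CL^{-3\beta})\int e^{-Z}G\,d\mu .
\]
So in either case, (\ref{slope}) together with (\ref{Alow}) or (\ref{Klow}) yields
\begin{equation}\label{final}
\int_{\mathcal R'}e^{-Z}\lambda(Z)(-\partial_yZ)\,d\mu\le(1+CL^{-\beta})|I| .
\end{equation}
On the small set $\mathcal R\setminus\mathcal R'$ the integrand is at most $CL^{-3}(\log L)(1+\hat J)$, by (\ref{slope}). Its integral there is at most $CL^{-1/4}(\log L)|I|$. Hence (\ref{final}) also holds with $\mathcal R$ in place of $\mathcal R'$.

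The integrand is non-negative. At any time when $Z_t(y')\ge\zup$ and $Z_t(y'')\le\zlo$, the substitution $z=Z_t(y)$ gives
\[
\int_I\one_{\mathcal R}\,e^{-Z}\lambda(Z)(-\partial_yZ)\,dy=\int_{\zlo}^{\zup}e^{-z}\lambda(z)\,dz\ge(1-CL^{-\beta})\Delta .
\]
For the last inequality we used that the expression inside the absolute value in (\ref{lambda}) has constant sign on $[\zlo,\zup]$, and that $-\int_0^\infty e^{-z}\log z\,dz=\gamma$. This proves the lemma.\qed

\section{Proof of Lemma \ref{lemseed}}\label{secseed}

Move the origin to $(t_*,z)$ and condition on $\F_{t_*}$. For integers $n\ge0$ and $j$ with $n+j$ even, consider the box
\[
\Gamma_{n,j}=[nL,(n+2)L]\times[j-10,j+10].
\]
Let $\xi_{n,j}$ solve $\partial_t\xi=\partial_x^2\xi+\epsilon\sigma(u)\one(u<1)\dot W$ in $\Gamma_{n,j}$, with zero data on the parabolic boundary. Call the box \emph{open} if $|\xi_{n,j}|\le N^{-1/3}$ throughout it, and \emph{closed} otherwise.

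\medskip\noindent{\it Open boxes propagate seeds.} Suppose that $\Gamma_{n,j}$ is open and $(nL,j)$ is a seed. We show that
\begin{equation}\label{grow}
u\ge1/(8K)\qquad\text{on }[(n+1)L,(n+2)L]\times[j-3,j+3].
\end{equation}
In particular $((n+1)L,j\pm1)$ are then seeds.

Take $n=j=0$, and put $\tilde u=u-\xi_{0,0}$ and $\alpha=1/(2K)$. A stochastic integral vanishes almost surely on the event that its quadratic variation vanishes. Applying this to a countable dense family of test functions shows that $(\partial_t-\partial_x^2)\tilde u=f(u)$, as distributions, on the open set $\{u<1\}$. On $\{u<\alpha\}$ we have $f(u)\ge u/2$, so there
\begin{equation}\label{super}
(\partial_t-\partial_x^2)\tilde u\ge\max\{0,\ \tilde u/2-N^{-1/3}\}.
\end{equation}
Also $\tilde u\ge0$ at $x=\pm10$. If $w\le\alpha/2$, then $\{\tilde u<w\}\subset\{u<\alpha\}$. So we may compare $\tilde u$ with any subsolution $w\le\alpha/2$, by applying the maximum principle on the set $\{\tilde u<w\}$.

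First compare with the Dirichlet heat flow of a continuous non-negative function below $\frac\eta2\one_{[0,\rho]}$ with mass $\eta\rho/4$. This gives $\tilde u(1,x)\ge k_0\cos(\pi x/20)$ with $k_0=\eta\rho/C$. For $t\ge1$ take
\[
w=k(t)\cos^2(\pi x/20),\qquad k(t)=\min\{k_0e^{(t-1)/4},\ \alpha/2\}.
\]
Then
\[
(\partial_t-\partial_x^2)w\le\Big(\frac14+\frac{\pi^2}{100}\Big)w-\frac{\pi^2}{200}k(t)\le\frac w2-N^{-1/3},
\]
so $\tilde u\ge w$ by (\ref{super}). Since $k$ reaches $\alpha/2$ in time $O(\log L)$, (\ref{grow}) follows.

\medskip\noindent{\it Closed boxes are rare.} We use a device of Hajek \cite{Haj}. Let $b=\sigma(u)\one(u<1)\in[0,1]$, and let $W'$ be an independent white noise on an extension of the probability space. By L\'evy's characterisation, each of
\[
\dot W^{(1)}=b\dot W+\sqrt{1-b^2}\,\dot W',\qquad\dot W^{(2)}=b\dot W-\sqrt{1-b^2}\,\dot W'
\]
is a white noise. Thus $\xi_{n,j}$ is the average of two Gaussian fields $\xi^{(1)}_{n,j}$ and $\xi^{(2)}_{n,j}$, which solve the same problem with forcing $\epsilon\dot W^{(1)}$ and $\epsilon\dot W^{(2)}$. Their variances are at most $C/N$. By the standard tail bound for Gaussian suprema,
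\[
\PP\big(\sup|\xi^{(i)}_{n,j}|>N^{-1/3}\big)\le e^{-N^{1/4}}.
\]
For fixed $i$, the fields of disjoint boxes are independent. Any $k$ boxes include at least $k/C$ disjoint ones. If these are all closed, the same $i$ is responsible for at least half of them. So any $k$ given boxes are all closed with probability at most $e^{-kN^{1/5}}$.

\medskip\noindent{\it Contours.} Consider oriented paths of open boxes, with steps $(n,j)\to(n+1,j\pm1)$, starting from $k$ consecutive boxes at level $0$. Suppose that $n$ is the first level they fail to reach. By the contour argument of \cite[Section 10]{Dur}, the cluster is then bounded by a contour of some length $m\ge n+k$. There are at most $C^m$ such contours, and each forces at least $m/C$ specified boxes to be closed. So this event has probability at most
\[
\sum_{m\ge n+k}C^me^{-mN^{1/5}/C}\le N^{-n-k}.
\]
For (ii), let $E_n$ be this event for the single starting box $\Gamma_{0,0}$. It is determined by time $(n+2)L$, and the stated properties follow from (\ref{grow}). For (i), take $t_*=0$. By (\ref{init}), all points of a left half-line are seeds when $\epsilon$ is small. Summing the last bound over $n$ and letting $k\to\infty$ shows that almost surely one of them starts an infinite open path. Now (\ref{grow}) gives (i).\qed

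\end{document}
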